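\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\RR}{{\mathcal R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title[Unique continuation and the Kowalski--Preiss conjecture]{Locally uniform measures: unique continuation and the Kowalski--Preiss conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kowalski and Preiss conjectured that a connected smooth hypersurface of $\R^{n+1}$ lies in a quadric if it meets all small balls centered on it in the same area as a hyperplane does. We disprove this for every $n\geq 8$. In the opposite direction, we prove the version of the conjecture for locally $n$-uniform measures, formulated by Engelstein and Guill\'en-Mola, in $\R^4$, and in all dimensions when the support is locally convex. We also extend their strong unique continuation theorem from planes to all quadrics in codimension one, and to locally uniformly distributed measures in any codimension.
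\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a nonzero Radon measure in $\R^{n+1}$, let $\Sigma=\supp\mu$, and let $w_k$ be the volume of the unit ball of $\R^k$, $k\geq1$. One calls $\mu$ {\bf locally $k$-uniform} if
\begin{equation}\label{e:unif}
\mu(B(x,r))=w_kr^k\quad\text{for all }x\in\Sigma,\ 0<r\leq1,
\end{equation}
and {\bf locally uniformly distributed} if, for each $0<r\le1$, the number $\mu(B(x,r))$ does not depend on $x\in\Sigma$. Balls are open.

Measures satisfying \eqref{e:unif} for all $r>0$ are called globally $k$-uniform. They are the blow-ups that appear in Preiss's rectifiability theorem \cite{Pre87}. Kowalski and Preiss \cite{KoP87} proved that the globally $n$-uniform measures in $\R^{n+1}$ are exactly the restrictions of $\HH^n$ to hyperplanes and, if $n\geq3$, to congruent copies of the cone
\[
\CC=\{q=0\},\qquad q(x)=x_4^2-x_1^2-x_2^2-x_3^2 .
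\]
The local problem has more solutions, such as the cylinders $\Sph^2\times\R^{n-2}$, and they proposed the following. We take the statement from the account in \cite{EG25}.

\begin{conjecture}[{\cite[Conjecture 5.14]{KoP87}}]\label{c:KP}
Let $\M\subset\R^{n+1}$ be a connected smooth hypersurface such that, at every $x\in\M$, we have $\HH^n(\M\cap B(x,r))=w_nr^n$ for all sufficiently small $r>0$. Then $\M$ lies in a quadric.
\end{conjecture}

Engelstein and Guill\'en-Mola recast this for measures. Singular points are now allowed, but the set is closed and the range of radii is fixed.

\begin{conjecture}[{\cite[Conjecture 1]{EG25}}]\label{c:EG}
If $\mu$ is locally $n$-uniform in $\R^{n+1}$, then every connected component of $\Sigma$ lies in a quadric.
\end{conjecture}

To our knowledge both statements were open for every $n\geq3$. By David, Kenig and Toro \cite{DKT01} and Preiss, Tolsa and Toro \cite{PTT09}, the support of a locally $n$-uniform measure is a $C^\infty$ hypersurface outside a closed set of dimension at most $n-3$. The closest work to ours is \cite{EG25}, whose main theorem says that if the support of a locally $k$-uniform measure is $C^2$ near a point where its mean curvature vector vanishes, then the component of that point is a $k$-plane.

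Our first result is that Conjecture \ref{c:KP} is false.

\begin{theorem}[Counterexample]\label{t:counter}
The connected analytic hypersurface
\[
\M=\{(x_1,x_2,x_3)\in(\R^3\setminus\{0\})^3:\ |x_3|=|x_1|+|x_2|\}\subset\R^9
\]
satisfies $\HH^8(\M\cap B(x,r))=w_8r^8$ whenever $x\in\M$ and $0<r\leq\min\{|x_1|,|x_2|\}$. No nonzero polynomial of degree at most $3$ vanishes on a nonempty open subset of $\M$. Consequently $\M\times\R^{n-8}$ disproves Conjecture \ref{c:KP} for every $n\geq8$.
\end{theorem}

The range of radii shrinks as $x_1$ or $x_2$ tends to $0$, so this does not contradict Conjecture \ref{c:EG}. After a dilation, however, \eqref{e:unif} holds at all points of $\M$ in a ball, centered on $\M$, as large as we please. A proof of Conjecture \ref{c:EG} for $n\geq8$ must therefore use the whole support.

Our next result shows that it suffices to verify Conjecture \ref{c:EG} on the Taylor series of a component at one point. Let $\RR$ be the set of \emph{regular} points, near which $\Sigma$ is a $C^\infty$ hypersurface. A \emph{cylinder} is a congruent copy of $(R\,\Sph^2)\times\R^{n-2}$, $R>0$.

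\begin{theorem}[Strong Unique Continuation]\label{t:SUC}
Let $\mu$ be locally $n$-uniform in $\R^{n+1}$, $n\geq3$. Then $\RR$ is real analytic, and for $z_0\in\RR$ the following hold.
\begin{enumerate}
\item[(a)] If the support of a second locally $n$-uniform measure is regular at $z_0$ and has contact of infinite order with $\Sigma$ there, then the two regular sets have the same component through $z_0$.
\item[(b)] If the restriction to $\Sigma$ of a nonzero polynomial of degree at most $2$ vanishes to infinite order at $z_0$, then the component of $\Sigma$ through $z_0$ is a hyperplane, a cylinder or a congruent copy of $\CC$.
\end{enumerate}
\end{theorem}

The same tools settle the first open case of Conjecture \ref{c:EG}.

\begin{theorem}[Classification]\label{t:class}
Let $\mu$ be locally $n$-uniform in $\R^{n+1}$ and let $M$ be a connected component of $\Sigma$. Suppose that $n=3$, or that $n\geq4$ and the second fundamental form is semidefinite at every regular point of $M$. Then $M$ is a hyperplane, a cylinder or a congruent copy of $\CC$. In particular, Conjecture \ref{c:EG} holds in $\R^4$.
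\end{theorem}

We have not been able to remove the convexity assumption when $n\geq4$. Conjecture \ref{c:EG} remains open in that range, and Conjecture \ref{c:KP} remains open for $3\leq n\leq7$.

Finally, we strengthen both theorems of \cite{EG25} in every codimension. A \emph{tangent measure} of a locally $k$-uniform measure at $z\in\Sigma$ is a weak limit of $r_j^{-k}\mu(z+r_j\,\cdot)$ with $r_j\to0$.

\begin{theorem}[Unique Continuation from Planes]\label{t:planes}
Let $0\in\Sigma$ and let $P$ be a $k$-plane through $0$. Then $P$ is a connected component of $\Sigma$ in each of the following cases.
\begin{enumerate}
\item[(a)] $\mu$ is locally $k$-uniform and, along some sequence $r_j\to0$, it has the tangent measure $\HH^k|_P$ at $0$ and $r_j^{-k-2}\int_{B(0,r_j)}y\,d\mu(y)\to0$.
\item[(b)] $\mu$ is locally uniformly distributed, $\dist(y,P)=o(|y|)$ as $y\to0$ in $\Sigma$, and $\dist(x,\Sigma)=o(|x|^4)$ as $x\to0$ in $P$.
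\end{enumerate}
\end{theorem}

When $\Sigma$ is $C^2$ near $0$, the vectors in (a) converge to a positive multiple of the mean curvature vector. So (a) is \cite[Theorem 1.1]{EG25} without its smoothness assumption. Part (b) improves \cite[Theorem 1.2]{EG25}, which requires $\Sigma=P$ in a whole ball.

\section{Proof of Theorem \ref{t:counter}: The counterexample}

We combine the mean value property of harmonic functions with Archimedes' theorem: for $\theta\in\Sph^2$, the map $\omega\mapsto|\omega-\theta|^2$ pushes the area of $\Sph^2$ forward to $\pi$ times Lebesgue measure on $[0,4]$. Archimedes' theorem also underlies the cone $\CC$ and Nimer's examples \cite{Nim22}. The reduction below is an elementary form of Harish-Chandra's formula \cite{HC57} for $SU(2)^3$.

\begin{proof}[Proof of Theorem \ref{t:counter}]
Let $V=\{b\in\R^3:b_3=b_1+b_2\}$, with unit normal $\nu=(1,1,-1)/\sqrt3$. The polynomial $p(b)=b_1b_2b_3$ is harmonic in $\R^3$, and $\partial_\nu^2p=\frac23(b_3-b_1-b_2)$ vanishes on $V$. Hence $p|_V$ is harmonic on $V$.

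Define $\Psi:V\times(\Sph^2)^3\to\R^9$ by $\Psi(b,\omega)=(b_1\omega_1,b_2\omega_2,b_3\omega_3)$. On the set where all $b_i>0$ it parametrizes $\M$, with area element $p(b)^2\,d\HH^2(b)\,d\omega_1d\omega_2d\omega_3$. For $x=\Psi(a,\theta)\in\M$, with all $a_i>0$, we have
\[
|x-\Psi(b,\omega)|^2=|a-b|^2+\tau_1+\tau_2+\tau_3,\qquad \tau_i=a_ib_i|\omega_i-\theta_i|^2 .
\]
By Archimedes' theorem, $d\omega_i$ pushes forward to $\pi\,d\tau_i/(a_ib_i)$ on $[0,4a_ib_i]$. If $|a-b|<r\leq\min_i a_i$, then $b_i>0$ and
\[
r^2-|a-b|^2\leq(a_i+b_i)^2-(a_i-b_i)^2=4a_ib_i .
\]
So $\tau$ ranges over the whole simplex $\{\tau_i\geq0,\ \sum\tau_i<r^2-|a-b|^2\}$, and
\[
\HH^8(\M\cap B(x,r))=\frac{\pi^3}{6}\int_{V\cap B(a,r)}\frac{p(b)}{p(a)}\,(r^2-|a-b|^2)^3\,d\HH^2(b).
\]
By the mean value property we may replace $p(b)$ by $p(a)$. The result is $\frac{\pi^3}6\cdot\frac{\pi r^8}4=w_8r^8$.

Suppose that a polynomial $Q$ of degree at most $3$ vanishes on a nonempty open subset of $\M$. The analytic function $Q\circ\Psi$ then vanishes on all of $V\times(\Sph^2)^3$, including where some $b_i<0$. Thus, for $|x_1|>|x_2|>0$, the polynomial $Q(x_1,x_2,\cdot)$ vanishes on the two spheres of radii $|x_1|\pm|x_2|$ about the origin of $\R^3$. Any line through the open inner ball meets these spheres in four points, so $Q(x_1,x_2,\cdot)$ vanishes on that ball. Hence $Q\equiv0$.

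Both properties pass to $\M\times\R^{n-8}$, the first by Fubini's theorem and the second by freezing the last $n-8$ variables.
\end{proof}

\section{Proof of Theorem \ref{t:planes}: Unique continuation from planes}

Let $\FF$ be the space of smooth functions on $[0,\infty)$ with compact support in $[0,1)$. Differentiation maps $\FF$ onto itself. If $\mu$ is locally uniformly distributed and $f\in\FF$, there is a constant $c_f$ such that the smooth function
\[
G_f(x)=\int f(|x-y|^2)\,d\mu(y)-c_f
\]
vanishes on $\Sigma$. Such functions are standard in the subject, see \cite{KoP87,Pre87,DKT01,KiP02}. We fix $f_0\in\FF$ with $f_0''>0$ on $[0,\frac14)$ and $f_0=0$ on $[\frac14,\infty)$, and put $G=G_{f_0}$.

For a linear $k$-plane $P$, write $y=y^P+y^\perp$ and let $\Delta_P$ be the Laplacian in the directions of $P$. Set $Df(s)=2kf'(s)+4sf''(s)$. For $x\in P$,
\begin{equation}\label{e:lapP}
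\Delta_P\big[f(|x-y|^2)\big]=(Df)(|x-y|^2)-4|y^\perp|^2f''(|x-y|^2).
\end{equation}
If $\mu$ is locally $k$-uniform and $0\in\Sigma$, then $\int (Df)(|y|^2)\,d\mu=\int_{\R^k}\Delta[f(|y|^2)]\,dy=0$. After a translation this gives
\begin{equation}\label{e:height}
\Delta_PG(z)=-4\int|(y-z)^\perp|^2f_0''(|y-z|^2)\,d\mu(y)\quad\text{for }z\in\Sigma,
\end{equation}
which is a form of the key equality of \cite[Lemma 3.1]{EG25}. Also, by differentiation of measures, a locally $k$-uniform $\mu$ equals $\HH^k|_\Sigma$ in any open set where $\Sigma$ lies in a smooth $k$-manifold. The next lemma is the propagation argument of \cite{EG25}.

\begin{lemma}\label{l:flat}
Let $\mu$ be locally $k$-uniform and $0\in\Sigma$. If $\Delta_PG(0)=0$, or if $\Sigma\subset P$ near $0$, then $P\subset\Sigma$ and $\dist(P,\Sigma\setminus P)\geq\frac12$.
\end{lemma}

\begin{proof}
If $\Sigma\cap B(0,r)\subset P$ with $r\le 1$, then the closed set $\Sigma$ has full $\HH^k$ measure in $P\cap B(0,r)$ and so contains it. Then $\Delta_PG=0$ on $P\cap B(0,r)$. Conversely, $\Delta_PG(0)=0$ gives $\Sigma\cap B(0,\frac12)\subset P$ by \eqref{e:height}. Apply these two facts alternately along chains of balls centered on $P$.
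\end{proof}

\begin{proof}[Proof of Theorem \ref{t:planes}]
(a) Insert the second order Taylor expansion of $G$ in the identity $r_j^{-k-2}\int_{B(0,r_j)}G\,d\mu=0$. In the limit we get $\frac{w_k}{2(k+2)}\Delta_PG(0)=0$, and Lemma \ref{l:flat} applies.

(b) Every $G_f$ is $o(|x|^4)$ on $P$, so $\Delta_PG_f(0)=\Delta_P^2G_f(0)=0$. Put $E_f(y)=2kf'(|y|^2)+4|y^P|^2f''(|y|^2)$. By \eqref{e:lapP}, these two equations read
\[
\int E_f\,d\mu=0,\qquad\int E_{Df}\,d\mu-4\int|y^\perp|^2E_{f''}\,d\mu=0 .
\]
Since they hold for all $f\in\FF$,
\begin{equation}\label{e:two}
\int|y^\perp|^{2i}\big(kg(|y|^2)+2|y^P|^2g'(|y|^2)\big)\,d\mu=0\quad\text{for }g\in\FF,\ i=0,1 .
\end{equation}
Choose $r_0\leq1$ such that $|y^P|^2\geq\frac k{k+1}|y|^2$ on $\Sigma\cap B(0,r_0)$. For nonincreasing $g\in\FF$ let $m_i(r)=\int|y^\perp|^{2i}g(|y|^2/r^2)\,d\mu$. Applying \eqref{e:two} to $g(\cdot/r^2)$ gives
\[
km_i(r)\leq rm_i'(r)\leq(k+1)m_i(r)\quad\text{for }0<r\le r_0 .
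\]
The left inequality yields $m_0(r)=O(r^k)$, hence $m_1(r)=O(r^{k+2})$. By the right inequality $r^{-k-1}m_1(r)$ is nonincreasing. As it is nonnegative and tends to $0$ with $r$, it vanishes. Thus $\Sigma\cap B(0,r_0)\subset P$.

Now \eqref{e:two} gives $rm_0'=km_0$. Letting $g$ increase to the indicator of $[0,1)$, we find that $r^{-k}\mu(B(0,r))$ is constant for $r\leq r_0$. So a multiple of a dilate of $\mu$ is locally $k$-uniform, and Lemma \ref{l:flat} applies to it.
\end{proof}

\section{Proof of Theorem \ref{t:SUC}: Strong unique continuation}

From now on $\mu$ is locally $n$-uniform in $\R^{n+1}$ and $n\geq3$. We use the usual compactness of such measures (compare \cite[Chapter 14]{Mat95}). If their supports contain $0$, a subsequence converges weakly to a locally $n$-uniform measure, the supports converge locally in Hausdorff distance, and the functions $G$ converge in $C^\infty_{\rm loc}$. Limits of dilates by factors tending to infinity are globally $n$-uniform, so the classification of \cite{KoP87} applies to them.

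On $\RR$, for a local unit normal $\nu$, let $A=\nabla\nu$ be the shape operator, $\kappa_1\geq\dots\geq\kappa_n$ its eigenvalues, and $H=\sum\kappa_i$. We call $z\in\Sigma$
\begin{itemize}
\item \emph{flat} if it lies on a hyperplane $P\subset\Sigma$ with $\dist(P,\Sigma\setminus P)\geq\frac12$;
\item \emph{curved} if $\nabla G(z)\neq0$;
\item \emph{conical} if some tangent measure at $z$ is a rotation of $\HH^n|_\CC$.
\end{itemize}

\begin{lemma}\label{l:tri}
Every point of $\Sigma$ is of exactly one of these types. Near a curved point, $\Sigma=\{G=0\}$ and $H\neq0$. Moreover $|H|\to\infty$ along any sequence in $\RR$ that tends to a conical point.
\end{lemma}

\begin{proof}
Let $z$ be curved, and suppose that points $p\in\{G=0\}\setminus\Sigma$ accumulate at $z$. Let $z'\in\Sigma$ be nearest to $p$. If $p$ is close to $z$, then $p-z'$ is not normal to the smooth hypersurface $\{G=0\}$ at $z'$. Tangent measures at $z'$ are then supported in a half of a hyperplane, contrary to \cite{KoP87}. So $\Sigma=\{G=0\}$ near $z$.

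At any $z\in\RR$, with tangent space $T$, differentiating $G|_\Sigma=0$ twice gives
\begin{equation}\label{e:HG}
|H(z)|\,|\nabla G(z)|=|\Delta_TG(z)| .
\end{equation}
At flat points $\nabla G=0$ by symmetry. So by Lemma \ref{l:flat}, $H\neq0$ at curved points. Flat and curved points are regular, hence not conical.

Suppose that $\nabla G(z)=0$ and $z$ is not conical. The support of a tangent measure at $z$ is then smooth at the origin. Blowing up again and taking a diagonal sequence, we obtain a tangent measure $\HH^n|_P$ at $z$ with $P$ a hyperplane. The quadratic form $\nabla^2G(z)$ vanishes on $P$, so $z$ is flat by Lemma \ref{l:flat}.

Finally, if $z$ is conical then $\nabla G(z)=0$, and $\Sigma\cap B(z,\frac14)$ lies in no hyperplane. By \eqref{e:height} the right side of \eqref{e:HG} is bounded below near $z$. This proves the last claim.
\end{proof}

The next lemma is our main tool. Write $S:S'=\tr(SS')$ and
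\[
X=\sum_i\kappa_i^2\Big(\kappa_i-\frac H2\Big)^2,\qquad Z=\frac H2\sum_i\kappa_i\Big(\kappa_i-\frac H2\Big)^2 .
\]
Derivatives of $H$ and $A$ are covariant derivatives on $\RR$.

\begin{lemma}[Key equations]\label{l:key}
On $\RR$ we have
\begin{align}
H^2&=2|A|^2,\label{e:1}\\
(HI+4A):\nabla^2H&=-4|\nabla H|^2-8Z-6X,\label{e:2}\\
(HI-2A):\nabla^2H&=2|\nabla A|^2-|\nabla H|^2+4Z.\label{e:3}
\end{align}
\end{lemma}

The proof is in Section \ref{s:key}. Equation \eqref{e:1} is known, see \cite[Corollary 3.1]{KoP87} and \cite{KaP89}. Equation \eqref{e:2} expresses the vanishing of the next term in the expansion of $\mu(B(x,r))$. For surfaces in $\R^3$ that term is computed in \cite[Proposition 6.5]{OH20}. Adding twice \eqref{e:3} to \eqref{e:2} gives
\begin{equation}\label{e:4}
3H\Delta H=4|\nabla A|^2-6|\nabla H|^2-6X .
\end{equation}

\begin{lemma}\label{l:cont}
The set $\RR$ is real analytic. If a connected embedded analytic hypersurface $N$ has contact of infinite order with $\Sigma$ at a point of $\RR$, then $N$ is an open subset of $\RR$.
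\end{lemma}

\begin{proof}
Near a curved point write $\Sigma$ as a graph, with induced metric $g_{ij}$. Since $H\neq0$, \eqref{e:4} is an analytic fourth order equation for the graph function whose principal symbol is a nonzero multiple of $(g^{ij}\xi_i\xi_j)^2$. Smooth solutions of analytic elliptic equations are analytic \cite{Mor58}. Near flat points there is nothing to prove.

The points of $N\cap\RR$ where the contact has infinite order form an open subset of $N$, by analyticity. A limit in $N$ of such points is not conical, because $H$ stays bounded. So it is regular, and the contact there has infinite order by continuity. We conclude by connectedness.
\end{proof}

To pass through singular points we need a counterpart of Lemma \ref{l:flat} for the cone, proved in Section \ref{s:cone}.

\begin{lemma}[Rigidity of the cone]\label{l:cone}
Suppose that $\HH^n|_\CC$ is a tangent measure at $0\in\Sigma$. Then $G=a\big(q+\Gamma_3+O(|x|^4)\big)$, where $a>0$ and $\Gamma_3$ is a cubic form. If $\Gamma_3$ vanishes on $\CC$, then $\CC$ is a connected component of $\Sigma$.
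\end{lemma}

\begin{proof}[Proof of Theorem \ref{t:SUC}]
Analyticity and (a) follow from Lemma \ref{l:cont}, applied to each measure in turn. In (b) we may assume that $z_0$ is curved. By analyticity the polynomial $Q$ vanishes on a connected neighborhood of $z_0$ in $\Sigma$, no open part of which lies in a hyperplane. So $Q$ has degree $2$, and $\nabla Q\neq0$ at some point of this neighborhood. By Lemma \ref{l:cont}, the component $N$ of $\{Q=0,\ \nabla Q\neq0\}$ through that point is open in $\RR$. Up to a rigid motion and a constant factor,
\[
Q=\sum_{i=1}^m\lambda_ix_i^2-\ell,\qquad\lambda_i\neq0,\quad\ell\in\{0,1,x_{m+1}\}.
\]

If $\ell=0$, then $N$ is dilation invariant. Hence $0\in\Sigma$, and $N$ lies in the support of every tangent measure at $0$. Thus $0$ is conical, and $N\subset\CC$ after a rotation. As $G$ vanishes on the cone $N$, so does $\Gamma_3$. Being analytic and odd, $\Gamma_3$ vanishes on $\CC$, and Lemma \ref{l:cone} applies.

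If $\ell\neq0$, let $V$ be the span of the coordinate directions occurring in $Q$, and let $B=\nabla^2Q|_V$. Then $\dim V\geq2$, and the normals $\nu$ of $N$ fill an open subset of the unit sphere of $V$. Equation \eqref{e:1} says
\[
(\tr B-\langle B\nu,\nu\rangle)^2=2\big(\tr B^2-2|B\nu|^2+\langle B\nu,\nu\rangle^2\big),
\]
and by analyticity this holds on the whole sphere. Take $\nu=e\cos\theta+e'\sin\theta$ with $e,e'$ orthonormal eigenvectors of $B$. The coefficient of $\cos4\theta$ shows that their eigenvalues agree. So $B$ is scalar, $\ell=1$, and $N=(R\,\Sph^{m-1})\times\R^{n+1-m}$. Now \eqref{e:1} gives $m=3$. The cylinder $N$ is open and closed in $\Sigma$, so it is the component of $z_0$.
\end{proof}

\subsection{Proof of the Key equations: Lemma \ref{l:key}}\label{s:key}

We use the heat equation, as was done for uniformly dense domains in \cite{MPS06}. Work near $z\in\RR$, in coordinates $x=y+\rho\nu(y)$ with $y\in\Sigma$. Let $p_j=\sum_i\kappa_i^j$ and
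\[
\phi=\tfrac12\log\det(I+\rho A)=\tfrac12H\rho-\tfrac14p_2\rho^2+\tfrac16p_3\rho^3-\tfrac18p_4\rho^4+O(\rho^5).
\]
The Euclidean Laplacian is $\partial_\rho^2+2\phi_\rho\partial_\rho+\Delta_\rho$, where $\Delta_\rho$ and $\nabla_\rho$ refer to the level sets of $\rho$. By the Codazzi equation $\Div A=\nabla H$,
\begin{equation}\label{e:var}
\begin{aligned}
\Delta_\rho\psi&=e^{-2\phi}\Div\big(e^{2\phi}(I+\rho A)^{-2}\nabla\psi\big)\\
&=\Delta\psi-\rho\big(2A:\nabla^2\psi+\langle\nabla H,\nabla\psi\rangle\big)+O(\rho^2).
\end{aligned}
\end{equation}

Let $\chi$ be a smooth cutoff with small support, equal to $1$ near $z$. The function
\[
u(x,t)=t^{-1/2}(4\pi t)^{-n/2}\int e^{-|x-y|^2/4t}\chi(y)\,d\mu(y)
\]
solves the heat equation in $\R^{n+1}$. Write $u=t^{-1/2}e^{-\rho^2/4t-\phi}v$. For $x$ near $z$, the function $|x-\cdot|^2$ has a unique, nondegenerate minimum on $\Sigma\cap\supp\chi$, with value $\rho^2$. By Laplace's method with parameters, $v$ has an asymptotic expansion $v_0+tv_1+t^2v_2+\cdots$ with smooth coefficients, which may be differentiated termwise. By \eqref{e:unif}, $t^{1/2}u=1+O(e^{-c/t})$ on $\Sigma$ near $z$. Hence $v_0=1$ and $v_1=v_2=0$ at $\rho=0$.

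In terms of $v$, the heat equation is $tv_t+\rho v_\rho=tLv$, where
\[
Lv=v_{\rho\rho}+\Delta_\rho v-2\langle\nabla_\rho\phi,\nabla_\rho v\rangle+Wv,\quad
W=-\phi_{\rho\rho}-\phi_\rho^2-\Delta_\rho\phi+|\nabla_\rho\phi|^2 .
\]
So $v_0\equiv1$, $(1+\rho\partial_\rho)v_1=W$ and $(2+\rho\partial_\rho)v_2=Lv_1$. At $\rho=0$ these give $W=0$ and $0=Lv_1=\partial_\rho^2v_1=\frac13W_{\rho\rho}$.

Since $W=\frac12p_2-\frac14H^2$ at $\rho=0$, we obtain \eqref{e:1}. By \eqref{e:var}, the vanishing of the coefficient of $\rho^2$ in $W$ reads
\[
\tfrac32p_4-\tfrac14(p_2^2+2Hp_3)+\tfrac14\Delta p_2+A:\nabla^2H+\tfrac34|\nabla H|^2=0 .
\]
From $p_2=H^2/2$ we get $\Delta p_2=H\Delta H+|\nabla H|^2$ and
\[
Hp_3-p_2^2=2Z,\qquad p_2^2+2Hp_3-6p_4=-8Z-6X .
\]
This proves \eqref{e:2}. The same substitutions turn Simons' identity, which for an arbitrary hypersurface of $\R^{n+1}$ is
\[
\tfrac12\Delta p_2=|\nabla A|^2+A:\nabla^2H+Hp_3-p_2^2,
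\]
into \eqref{e:3}.\qed

\subsection{Proof of the Rigidity of the cone: Lemma \ref{l:cone}}\label{s:cone}

A form of degree $m$ that is $o(|x|^m)$ on $\Sigma$ vanishes on $\CC$. A polynomial that vanishes on $\CC$ is a multiple of $q$, as one sees by dividing in the variable $x_4$. Let $G_{f,m}$ be the term of degree $m$ in the Taylor series of $G_f$ at $0$. It follows that $G_{f,1}=0$ and $G_{f,2}=a_fq$ for some number $a_f$. Since $\Delta q=-4$ and $\int(Df)(|y|^2)\,d\mu=0$,
\[
a_f=-\tfrac14\Delta G_f(0)=-\tfrac12\int_{\R^n}f'(|y|^2)\,dy .
\]
In particular $a=a_{f_0}>0$.

The same holds for the functions $G_f^0$ of the measure $\HH^n|_\CC$. Put $\tau=\mu-\HH^n|_\CC$. Then $\int g(|y|^2)\,d\tau=0$ for $g\in\FF$, and the equalities $G_{f,2}=G^0_{f,2}$ give $\int g(|y|^2)\langle x,y\rangle^2\,d\tau(y)=0$ for all $g\in\FF$ and all $x$. Expanding $f(|y|^2-2\langle x,y\rangle+|x|^2)$, we deduce that
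\[
F_f(x):=G_{f,4}(x)-G^0_{f,4}(x)=\tfrac23\int f^{(4)}(|y|^2)\langle x,y\rangle^4\,d\tau(y)
\]
and that $F_f$ is harmonic. Moreover
\[
q(\partial)^2F_f=16J(f),\qquad J(f):=\int f^{(4)}(|y|^2)\,q(y)^2\,d\mu(y).
\]

Now assume that $\Gamma_3$ vanishes on $\CC$. It is then a multiple of $q$, so $G|_\Sigma=0$ gives
\begin{equation}\label{e:q4}
q(x)=O(|x|^4)\quad\text{on }\Sigma .
\end{equation}
We claim that $a_f=0$ implies $J(f)=0$. Indeed, if $a_f=0$ then $G_{f,3}$ is a multiple of $q$, and so is $O(|x|^5)$ on $\Sigma$. Hence $G_{f,4}=O(|x|^5)$ on $\Sigma$, and $G_{f,4}$ vanishes on $\CC$. So does $G^0_{f,4}$, because $\CC$ is dilation invariant. Write $x=(x',x_4,x'')\in\R^3\times\R\times\R^{n-3}$. The average of $F_f$ over $O(3)\times O(1)\times O(n-3)$ is then a harmonic polynomial of the form $q\cdot(\alpha|x'|^2+\beta x_4^2+\gamma|x''|^2)$, with $\gamma=0$ if $n=3$. Its Laplacian is
\[
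-(18\alpha+2\beta)|x'|^2+6(\alpha+\beta)x_4^2+\gamma\big(2(n-3)q-4|x''|^2\big),
\]
so $\alpha=\beta=\gamma=0$. The operator $q(\partial)^2$ commutes with the averaging, and the claim follows.

By linearity, $J(f)=c\,a_f$ on $\FF$ for some constant $c$. For $f=f_0(\cdot/r^2)$ we have $a_f=ar^{n-2}$, while $J(f)=O(r^n)$ by \eqref{e:q4}. Therefore $c=0$. As $f^{(4)}$ is an arbitrary element of $\FF$, we conclude that $\Sigma\cap B(0,1)\subset\CC$.

Because of the tangent measure, $\Sigma\cap B(0,1)$ meets both hypersurfaces $\CC\cap\{\pm x_4>0\}$. The points where it does are not conical, hence regular. Lemma \ref{l:cont} now shows that both hypersurfaces are open in $\RR$, so $\mu\geq\HH^n|_\CC$. These two measures give the same mass to unit balls centered on $\CC$. So they agree in a neighborhood of $\CC$, and $\CC$ is a component of $\Sigma$.\qed

\section{Proof of Theorem \ref{t:class}: Classification}

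We may assume that $M$ has no flat points, and we orient its regular part so that $H>0$. By \eqref{e:1}, $\kappa_1+\kappa_2\leq\sqrt2|A|=H$. When $n=3$ this says $\kappa_3\geq0$. So under either hypothesis
\begin{equation}\label{e:convex}
0\leq\kappa_i\leq H/\sqrt2\quad\text{on }M\cap\RR .
\end{equation}

\subsection{Components with a conical point}

Let $0\in M$ have the tangent measure $\HH^n|_\CC$, and put $\Gamma=G/a=q+\Gamma_3+O(|x|^4)$. By Lemma \ref{l:cone} it is enough to show that $\Gamma_3(p)=0$ for each $p\in\CC$ with $p_4\neq0$.

The function $r^{-2}\Gamma(rx)$ is smooth near $(r,x)=(0,p)$ and equals $q$ at $r=0$. By the implicit function theorem, its zeros with $r>0$ in a suitable neighborhood of $(0,p)$ give a connected set of points $rx$ in $\{G=0,\ \nabla G\neq0\}$. This set meets $\Sigma$ and accumulates at $0$, so it lies in $M$ by Lemma \ref{l:tri}. In particular, for small $r>0$ there is a curved point $y=rp+O(r^2)$ in $M$.

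We compute at $y$, where $|\nabla\Gamma|$ is comparable to $r$. Let $\Pi$ be the projection onto the tangent space. The operator $A=\pm\Pi\nabla^2\Gamma\,\Pi/|\nabla\Gamma|$ differs by $O(1)$ from the shape operator of $\CC$ at $rp$, whose nonzero eigenvalues are $c/r,c/r$ for some $c=c(p)>0$. Thus $\kappa_1,\kappa_2=c/r+O(1)$ and $\kappa_i=O(1)$ for $i\geq3$. With $s=\sum_{i\geq3}\kappa_i$, equation \eqref{e:1} reads
\[
2s(\kappa_1+\kappa_2)=(\kappa_1-\kappa_2)^2-s^2+2\sum_{i\geq3}\kappa_i^2=O(1).
\]
So $s=O(r)$, and \eqref{e:convex} gives $\kappa_3=O(r)$.

Euler's identity and $\Gamma(y)=0$ give
\begin{gather*}
\langle y,\nabla\Gamma\rangle=\Gamma_3(y)+O(r^4),\qquad\langle\nabla^2\Gamma\,y,y\rangle=4\Gamma_3(y)+O(r^4),\\
\nabla^2\Gamma\,y=\nabla\Gamma+O(r^2).
\end{gather*}
Let $v=\Pi y=y-\sigma\nabla\Gamma$, where $\sigma=\langle y,\nabla\Gamma\rangle/|\nabla\Gamma|^2=O(r)$. Then
\[
\langle\nabla^2\Gamma\,v,v\rangle=2\Gamma_3(y)+O(r^4),\qquad\nabla^2\Gamma\,v=\nabla\Gamma+O(r^2).
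\]
The second relation gives $|Av|=O(r)$. Therefore
\[
|\langle\nabla^2\Gamma\,v,v\rangle|=|\nabla\Gamma|\,\langle Av,v\rangle\leq|\nabla\Gamma|\Big(\frac{|Av|^2}{\kappa_2}+\kappa_3|v|^2\Big)=O(r^4).
\]
Hence $\Gamma_3(y)=O(r^4)$, that is, $\Gamma_3(p)=0$. We conclude that $M=\CC$.

\subsection{Smooth components}

It remains to treat the case where all points of $M$ are curved. Then $M$ is a complete connected hypersurface with nonnegative sectional curvature and scalar curvature $H^2/2>0$. By Sacksteder's theorem \cite{Sac60}, such a hypersurface bounds a convex set.

Call a closed convex set $K\neq\R^{n+1}$ with nonempty interior \emph{admissible} if $\partial K$ consists of curved points of some locally $n$-uniform measure. Then $\partial K$ is smooth, is open and closed in the support, and satisfies \eqref{e:convex} with $H>0$. It is connected, since $K$ is not a slab. We must show that admissible sets are solid cylinders.

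\begin{lemma}\label{l:max}
If $K$ is admissible and $H$ attains its maximum or its minimum on $\partial K$, then $K$ is a solid cylinder of radius $2/H$.
\end{lemma}

\begin{proof}
By \eqref{e:convex}, $0\leq X\leq2Z$, and both $HI+4A$ and $HI-A$ are positive definite. Equation \eqref{e:2} gives $(HI+4A):\nabla^2H\leq0$. Adding five times \eqref{e:3} to \eqref{e:2} gives
\[
6(HI-A):\nabla^2H+9|\nabla H|^2=10|\nabla A|^2+12Z-6X\geq0 .
\]
In either case $H$ is constant, by the strong maximum principle. Then \eqref{e:2} forces $X=0$, so the principal curvatures are $H/2,H/2,0,\dots,0$, and \eqref{e:4} gives $\nabla A=0$. Hence $\ker A$ is a fixed subspace of $\R^{n+1}$, and $\partial K$ is its product with an umbilic surface of $\R^3$.
\end{proof}

Limits of sets below are taken locally in Hausdorff distance, along subsequences.

\begin{lemma}\label{l:limit}
Let $K_j\to K$, where $K_j$ is admissible for $\mu_j$ and $\mu_j\rightharpoonup\mu_\infty$. Suppose that $0\in\partial K_j$ and $H_j\leq\Lambda$ on $\partial K_j\cap B(0,j)$. Assume that $K$ contains no hyperplane, or that $\inf_jH_j(0)>0$. Then $K$ is admissible for $\mu_\infty$, $\partial K_j\to\partial K$, and $H_j(x_j)\to H(x)$ whenever $\partial K_j\ni x_j\to x$.
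\end{lemma}

\begin{proof}
Let $S=\lim\partial K_j\subset\partial K\cap\supp\mu_\infty$. By the curvature bound, around each of its points in $B(0,j-1)$ the set $\partial K_j$ contains a graph over a tangent disc of fixed radius, with uniformly bounded $C^2$ norm. So $S$ contains a $C^1$ graph around each of its points. Consequently $S$ has no conical points, and it is open and closed in $\supp\mu_\infty$.

Suppose that $S$ has a flat point. Then $K$ contains a hyperplane, so $\partial K$ consists of one or two parallel hyperplanes. The functions $\varphi_j$ describing the graphs at $0$ thus tend to $0$ in $C^1$. Testing $H_j=\pm\Div\big(\nabla\varphi_j/\sqrt{1+|\nabla\varphi_j|^2}\big)$ against a cutoff, and using $0<H_j\leq\Lambda$, we see that $H_j^3\to0$ in $L^2$ on a smaller disc. By \eqref{e:4},
\[
\Delta H_j^3=H_j(4|\nabla A_j|^2-6X_j)\geq-6\Lambda^2H_j^3 .
\]
In graph coordinates this is a uniformly elliptic inequality in divergence form. The local $L^2$--$L^\infty$ bound for subsolutions \cite[Theorem 8.17]{GT01} gives $H_j(0)\to0$. So neither assumption of the lemma holds, a contradiction.

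Thus all points of $S$ are curved. In particular $K$ lies in no hyperplane, so it has interior points and $S=\partial K$. The convergence of $H_j$ follows from \eqref{e:HG} and the smooth convergence of the functions $G$.
\end{proof}

Let $K$ be admissible and let $\Lambda=\sup_{\partial K}H$.

\smallskip
\emph{Step 1: $\Lambda<\infty$.} Otherwise there are $x_j\in\partial K$ with $H(x_j)\geq j$ and $H\leq2H(x_j)$ on $\partial K\cap B(x_j,j/H(x_j))$. To find $x_j$, start at any point with $H\geq j$, and move to a point violating the second condition as long as there is one. The process stops, since otherwise the points would converge while $H\to\infty$.

Apply Lemma \ref{l:limit} to $H(x_j)(K-x_j)$. The limit is admissible for a globally uniform measure. The support of that measure is connected, so it consists of curved points. This is false for a hyperplane and for $\CC$.

\smallskip
\emph{Step 2: a cylindrical limit.} Choose $x_j\in\partial K$ with $H(x_j)\to\Lambda$. By Lemmas \ref{l:limit} and \ref{l:max}, the sets $K_j=K-x_j$ converge to a solid cylinder $T$ of radius $2/\Lambda$.

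\smallskip
\emph{Step 3: an admissible $K'\subset T$ with $H\leq\Lambda$ equals $T$.} Choose $y_j\in\partial K'$ along which $H$ tends to its infimum $\lambda$. The limit of $K'-y_j$ lies in a translate of $T$, so it contains no hyperplane. By the same two lemmas, $\lambda>0$ and this limit is a solid cylinder of radius $2/\lambda$. Comparing radii gives $\lambda\geq\Lambda$. So $H\equiv\Lambda$ on $\partial K'$, and $K'=T$ by Lemma \ref{l:max}.

\smallskip
\emph{Step 4: conclusion.} Suppose that the recession cone of $K$ is not a linear subspace. Then there is a vector $e$ such that $K+te\subset K$ for $t\geq0$, while $K$ contains no ray of direction $-e$. Fix $p$ on the axis of $T$. For large $j$ the point $p$ is interior to $K_j$, so $p-t_je\in\partial K_j$ for some $t_j>0$. The sets $K_j+t_je\subset K_j$ have $p$ on their boundary. By Lemma \ref{l:limit}, centered at $p$, they converge to an admissible $K'\subset T$ with $H\leq\Lambda$ and $p\in\partial K'$. This contradicts Step 3.

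Hence the recession cone is a subspace, and $K$ is the product of this subspace and a compact convex set. So $H$ attains its maximum, and $K$ is a solid cylinder by Lemma \ref{l:max}. This proves Theorem \ref{t:class}.\qed

\begin{thebibliography}{MPS06}

\bibitem[DKT01]{DKT01} G. David, C. Kenig and T. Toro, \emph{Asymptotically optimally doubling measures and Reifenberg flat sets with vanishing constant}, Comm. Pure Appl. Math. 54 (2001), 385--449.

\bibitem[EG25]{EG25} M. Engelstein and I. Guill\'en-Mola, \emph{Unique continuation for locally uniformly distributed measures}, arXiv:2501.13869.

\bibitem[GT01]{GT01} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem[HC57]{HC57} Harish-Chandra, \emph{Differential operators on a semisimple Lie algebra}, Amer. J. Math. 79 (1957), 87--120.

\bibitem[KaP89]{KaP89} L. Karp and M. Pinsky, \emph{Volume of a small extrinsic ball in a submanifold}, Bull. London Math. Soc. 21 (1989), 87--92.

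\bibitem[KiP02]{KiP02} B. Kirchheim and D. Preiss, \emph{Uniformly distributed measures in Euclidean spaces}, Math. Scand. 90 (2002), 152--160.

\bibitem[KoP87]{KoP87} O. Kowalski and D. Preiss, \emph{Besicovitch-type properties of measures and submanifolds}, J. Reine Angew. Math. 379 (1987), 115--151.

\bibitem[MPS06]{MPS06} R. Magnanini, J. Prajapat and S. Sakaguchi, \emph{Stationary isothermic surfaces and uniformly dense domains}, Trans. Amer. Math. Soc. 358 (2006), 4821--4841.

\bibitem[Mat95]{Mat95} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem[Mor58]{Mor58} C. B. Morrey, \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations. I}, Amer. J. Math. 80 (1958), 198--218.

\bibitem[Nim22]{Nim22} A. D. Nimer, \emph{Conical $3$-uniform measures: a family of new examples and characterizations}, J. Differential Geom. 121 (2022), 57--99.

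\bibitem[OH20]{OH20} J. O'Hara, \emph{Residues of manifolds}, arXiv:2012.01713.

\bibitem[Pre87]{Pre87} D. Preiss, \emph{Geometry of measures in $\R^n$: distribution, rectifiability, and densities}, Ann. of Math. 125 (1987), 537--643.

\bibitem[PTT09]{PTT09} D. Preiss, X. Tolsa and T. Toro, \emph{On the smoothness of H\"older doubling measures}, Calc. Var. Partial Differential Equations 35 (2009), 339--363.

\bibitem[Sac60]{Sac60} R. Sacksteder, \emph{On hypersurfaces with no negative sectional curvatures}, Amer. J. Math. 82 (1960), 609--630.

\end{thebibliography}
\end{document}
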